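# Finite-time self-contact and corner formation in the 2-D Peskin problem with a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a closed Hookean string in a planar viscous fluid can become singular in finite time under a $C^\infty$, compactly supported body force. The string starts as a circle at rest. At the singular time two distinct material points meet, and at each of them the string forms a corner and its stretch becomes discontinuous. The result holds for Stokes flow and for Navier–Stokes flow at every Reynolds number. The unforced problem remains open.

## 1. Introduction

The 2-D immersed boundary problem for a Hookean string $X(s,t)$, $s\in\mathbb T=\mathbb R/2\pi\mathbb Z$, is

$$\varrho(u_t+u\cdot\nabla u)-\Delta u+\nabla p=\int_{\mathbb T}X_{ss}\,\delta(\cdot-X)\,ds+F,\qquad \operatorname{div}u=0,\qquad X_t=u(X,t).\tag{1}$$

Here $\varrho\ge0$ is the Reynolds number, and $\varrho=0$ is the Peskin problem. A solution is *classical* if $X$ is a smooth family of embeddings, $u$ is continuous, and $u,p$ are smooth up to the curve from each side and vanish at infinity.

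### Previous results

The known results concern $F=0$.

- Lin–Tong [1] and Mori–Rodenberg–Spirn [2] proved local well-posedness and stability of circles. By [2], a singularity requires that $\|X\|_{C^{1,\alpha}}$ blow up or that the well-stretched constant $\inf|X(s)-X(s')|/|s-s'|$ degenerate.
- Well-posedness in critical spaces was obtained in [3–6]. In particular, small corners are smoothed instantly [6], also in 3-D [7].
- Tong [8] asked whether singularities can form, and proved global regularity for purely tangential motion.
- Tong–Wei [9] proved global regularity when initially $|\arg[X_s(s)X_s(s')/(X(s)-X(s'))^2]|<\pi/4$ for all $s\neq s'$. This is the strongest large-data result.
- For $\varrho>0$, Tong–Wei [10] proved local well-posedness, a blow-up criterion, and global existence near equilibrium.

To my knowledge, no finite-time singularity of (1) was known, with or without a force. In related no-slip problems, contact is impossible for rigid discs [11] and for elastic beams [12]. Known contact results use slip [13] or a vacuum between the approaching arcs [14].

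### The new result

**Theorem.** Let $\varrho\ge0$ and $T>0$. There exist $F\in C_c^\infty(\mathbb R^2\times(0,\infty);\mathbb R^2)$ and a classical solution of (1) on $[0,T)$, with $X(s,0)=(\cos s,\sin s)$ and $u(\cdot,0)=0$, such that:

**(a)** The velocity is bounded, and $C^{-1}\le|X_s|\le C$ on $[0,T)$.

**(b)** As $t\to T$, $X(\cdot,t)$ converges uniformly to a curve $X_*$ that is smooth for $s\ne0,\pi$ and satisfies
$$X_*(s)=-X_*(s+\pi)=s\,\mathbf t_\pm\qquad(0\le\pm s\le1).$$
The vectors $\mathbf t_+,\mathbf t_-$ are not parallel and have different lengths.

**(c)** The width $d(t)$ of the neck at the origin satisfies $\log\log(1/d)=(T-t)^{-1}+O(1)$. The curvature and the vorticity at the neck have size $d^{-1+o(1)}$.

**(d)** Near the origin, $F$ vanishes to infinite order on $\{t=T\}$.

By (b), both alternatives in the criterion of [2] occur. The well-stretched constant tends to $0$, and $\|X\|_{C^{1,\alpha}}\to\infty$ for every $\alpha>0$. The singularity is caused by the elasticity of the string: without it, $F$ generates a smooth planar flow, which cannot bring two points together.

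The force is used essentially in the proof. I do not claim blow-up for $F=0$.

### The mechanism

This paragraph is only motivation. Let two strands, a distance $h(x)$ apart, slide in opposite directions with speed $c$. Friction changes their stretch $a$, so they pump fluid out of the neck. The resulting suction balances their tension. The lubrication equations are

$$a_x=2c/h,\qquad p_x=12c(a-1)/h^2,\qquad h_{xx}=-2p.$$

They have an explicit solution with $h_x^2=8\sqrt3\,c\log(h/h(0))$. Hence a neck with a fixed opening angle at distance one has width $e^{-\mathrm{const}/c}$. If the sliding stops in finite time, the neck closes.

Sections 2–4 construct exact steady necks of the full Stokes system. Section 5 shows that they converge to a cone as $c\to0$. Section 6 makes $c$ depend on time and removes the error to infinite order. Section 7 closes the curve.

Absorbing a flat error into the force follows recent work on forced blow-up [15, 16]. Treating the geometry as a slowly varying wedge goes back to Cox's formal theory of contact lines [17].

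## 2. The equations near the neck

Until Section 7 we work near the origin, with configurations invariant under $\mathbf x=(x,y)\mapsto-\mathbf x$. The upper strand is $y=Y(x,t)$ and the lower strand is $y=-Y(-x,t)$. Put

$$h=Y(x)+Y(-x),\quad B=Y_x,\quad u=(\psi_y,-\psi_x),\quad\omega=\Delta\psi,$$

with $\psi$ and $p$ even. The upper strand carries the label $s=s_0(t)+\int_0^x dx/a$, where $\dot s_0=-c(t)$. Thus $X_s=a(1,B)$.

The condition $X_t=u(X)$ holds if, on both sides of the upper strand,

$$\psi=-\int_0^xY_t\,dx,\qquad\psi_y=a\Big(c-\partial_t\int_0^x\frac{dx}a\Big).\tag2$$

Let $[\,\cdot\,]$ denote the value above minus the value below. The force balance on the string is $\partial_x(a,aB)+[\omega](1,B)-[p](-B,1)=0$, that is,

$$a_x+[\omega]+[p]B=0,\qquad aB_x-[p](1+B^2)=0.\tag3$$

A *steady neck* solves the homogeneous Stokes equations off the strands, satisfies (3), and satisfies (2) without the time derivatives.

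**Coordinates.** We parametrize the strand by $\zeta=c\int_0^xdx/h$. Subscripts $e$ and $o$ denote even and odd parts in $\zeta$, and $S=2B_o$. Given $B(\zeta)$ and $h(0)$, the geometry is recovered from

$$c\,h_\zeta=Sh,\quad c\,x_\zeta=h,\quad c\,m_\zeta=B_eh,\quad x(0)=m(0)=0,\quad Y=m+h/2.\tag4$$

The film between the strands is parametrized by a strip:
$$\Phi(\zeta,\eta)=(x,\,m+h\eta),\qquad|\eta|\le\tfrac12.$$
The outer region above the upper strand is parametrized by a half-plane, with points $r\mathbf e$, where $r\ge0$, $|\mathbf e|=1$, $e_2\ge0$:
$$\Phi(r\mathbf e)=x(r)\,\mathbf e+\big(0,\ m(r)e_1+h(r)/2\big).$$
The boundary of this half-plane is the $\zeta$-line. On the line and on the strip we write $r=|\zeta|$. In the variable $\mathbf x'=x(r)\mathbf e$, the outer map is $\mathbf x'+(0,G(\mathbf x'))$ with $|\nabla G|\lesssim\sup|B|$. So it is a diffeomorphism onto its image when slopes are small.

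**The steady operator.** Write $\psi=ch\Psi$, $p=cP/h$ in the film, and $\psi=c(y+h\Psi^o)$, $p=cP^o/h$ in the outer region. Let $\Omega$ and $\Omega^o$ denote $h\omega/c$ in the two regions. Put

$$\partial=c\,\partial_\zeta,\qquad D_j=\partial-(B_e+S\eta)\partial_\eta+jS .$$

In the film, $\partial_x(h^jv)=h^{j-1}D_jv$ and $\Omega=\Psi_{\eta\eta}+D_0D_1\Psi$. The steady equations are $\mathcal F_c=0$, where $\mathcal F_c$ has five components:

$$\begin{aligned}
\mathcal F^1&=(D_{-1}P-\Omega_\eta,\ P_\eta+D_{-1}\Omega)&&\text{in the film},\\
\mathcal F^2&=(\Psi,\ \Psi_\eta-a)&&\text{at }\eta=\tfrac12,\\
\mathcal F^3&=c^{-1}h^2(\nabla p-\Delta u)&&\text{in the outer region},\\
\mathcal F^4&=(\psi/(ch),\ \psi_y/c-a)&&\text{on its boundary},\\
\mathcal F^5&=\big(a_\zeta+\Omega^o-\Omega+(P^o-P)B,\ \ aB_\zeta+(P-P^o)(1+B^2)\big)&&\text{on the strand}.
\end{aligned}$$

These expressions do not involve $h(0)$. They are also *causal*: their values at radius $r$ depend only on the unknowns at radii at most $r$.

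Let $b=\sqrt{12}$. Our unknown is $U=(\tilde a,\tilde B,\tilde\Psi,\tilde P,\Psi^o,P^o)$, where

$$a=1+2\zeta+\tilde a,\quad B=b\zeta+\tilde B,\quad\Psi=(\eta^2-\tfrac14)(1+4\zeta\eta)+\tilde\Psi,\quad P=-b+2S\eta+\tilde P.\tag5$$

We write $\tilde S=2\tilde B_o$, and $\langle\cdot\rangle$ for the average in $\eta$.

## 3. The linear problem

### Weights

Let $\epsilon>0$ be small and $0<c_0\le\epsilon^3$. The regularity level is an integer $n\ge1$. Constants $C$ and $\delta>0$ may depend on $n$, and $c_0$ is taken small depending on $n$. Constants never depend on $c_0$, and they do not depend on $\epsilon$ until it is fixed in Proposition 3.

Norms are attached to $c_0$. Operators are evaluated, by the same formulas, for complex $c$ in the disc $\mathbb D=\{|c-c_0|<\delta c_0\}$.

Fix a smooth odd $\Lambda$ with $0\le\Lambda'\le1$, $\Lambda(v)=v$ on $[0,4]$, and $\Lambda$ constant on $[5,\infty)$. Set $\hat\zeta=\epsilon\Lambda(\zeta/\epsilon)$ and

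$$z=\frac\zeta{c_0},\quad\vartheta=(c_0+\hat r^2)^{1/2},\quad S_0=2b\hat\zeta,\quad h_0=\exp\Big(\frac1{c_0}\int_\epsilon^rS_0\Big),\quad W=e^{r/\epsilon}h_0^\alpha .$$

Then $\vartheta\le6\epsilon$. An outward step of length $1/\vartheta$ in $z$ increases $\log h_0$ by an amount comparable to $1$. Hence, for fixed $\gamma\ge0$, $\kappa>0$, $0\le\alpha\le\frac12$, and for $z\ge0$,

$$\int_0^rW\vartheta^\gamma d\zeta\lesssim W\vartheta^{\gamma+1},\quad\int_0^zh_0^\kappa\vartheta^\gamma dz\lesssim h_0^\kappa\vartheta^{\gamma-1},\quad\int_z^\infty\frac{W\vartheta^\gamma}{h_0}dz\lesssim\frac{W\vartheta^{\gamma-1}}{h_0}.\tag6$$

### Spaces

On the half-plane we use the flat coordinate $w=\mathbf e\,c_0^{-1}\int_0^rh_0$. The length $\rho=h_0/\vartheta$ satisfies $\rho\simeq\rho(0)+|w|$. A *cell* is the part of the half-plane within distance $(\rho(0)+|w|)/4$ of a point $w$.

The norm of $\mathcal C^k_\gamma$ is the supremum over cells of $(W\vartheta^\gamma)^{-1}$ times the $C^{k,1/2}$ norm on the cell rescaled to unit size. The same definition applies on the line. There it is the $C^{k,1/2}$ norm on the scale $1/\vartheta$ in $z$.

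On the strip, for $k\ge n-1$, put

$$\|v\|_{\mathcal S^k_\gamma}=\sup_{z_0}\sum_{j=0}^n\frac{\|\partial_z^jv\|_{C^{k-j,1/2}(|z-z_0|\le1)}}{W\vartheta^{\gamma+j}(z_0)} .$$

The Hölder norms are taken in $(z,\eta)$, and $C^{-1,1/2}$ consists of the distributions $f_0+\operatorname{div}f_1$ with $f_i\in C^{0,1/2}$.

We use the following rules.

1. Products add the indices $\gamma$, with one factor measured using $W=1$. A multiplier of $\mathcal S^{n-1}$ is taken in $\mathcal S^n$.
2. The operators $\partial_z$ and $h_0\nabla_w$ map $\mathcal C^k_\gamma$ to $\mathcal C^{k-1}_{\gamma+1}$. The operators $\partial_z,\partial_\eta$ map $\mathcal S^k_\gamma$ to $\mathcal S^{k-1}_\gamma$.
3. On the line, $\mathcal C^k_\gamma\subset\mathcal S^k_\gamma$ for $k\ge n$. Traces of $\mathcal S^n_\gamma$ lie in $\mathcal C^n_{\gamma-1/2}$.
4. If $g\in\mathcal C_\gamma^k$ on the line is even, then $g(r)\in\mathcal C^k_\gamma$ on the half-plane. If $g$ is odd, the same holds for $g(r)\mathbf e$.

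The first three are immediate. For the fourth, subtract the Taylor polynomial at $0$.

The space $\mathcal X^n_\alpha$ consists of those $U$ with $\tilde a(0)=\tilde B(0)=0$, with $\tilde\Psi,\tilde P$ even in $(z,\eta)$, and with

$$\tilde a_\zeta,\tilde B_\zeta\in\mathcal C^n_{1/2},\quad\tilde\Psi\in\mathcal S^{n+2}_{3/2},\quad|\tilde P|\lesssim W\vartheta^{1/2},\quad\nabla_{z,\eta}\tilde P\in\mathcal S^{n-1}_{3/2},\quad\Psi^o\in\mathcal C^{n+2}_{-1/2},\quad P^o\in\mathcal C^n_{3/2}.$$

Using (6), and the fact that the $C^{-1,1/2}$ norm of a gradient controls the $C^{0,1/2}$ seminorm, these bounds give

$$\tilde a,\tilde B\in\mathcal C^{n+1}_{3/2},\qquad\langle\tilde P\rangle\in\mathcal C^n_{1/2},\qquad\tilde P-\langle\tilde P\rangle\in\mathcal S^n_{3/2}.\tag7$$

The target space for the five components, the first being odd, is

$$\mathcal Y^n_\alpha=\mathcal S^{n-1}_{3/2}\times(\mathcal S^{n+2}_{3/2}\times\mathcal S^{n+1}_{3/2})\times\mathcal C^{n-1}_{5/2}\times(\mathcal C^{n+2}_{-1/2}\times\mathcal C^{n+1}_{1/2})\times\mathcal C^n_{1/2}.$$

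Both norms are written $\|\cdot\|_{n,\alpha}$.

### The model operator

With $\Delta_c=\partial^2+\partial_\eta^2$, define $\mathcal L_c$ by

$$\begin{aligned}
\mathcal L^1U&=\big(\partial\tilde P-\Delta_c\tilde\Psi_\eta-S_0\langle\tilde P\rangle+\tfrac12S_{0,\zeta}\tilde S,\ \ \tilde P_\eta+\partial\Delta_c\tilde\Psi\big),\\
\mathcal L^2U&=(\tilde\Psi,\ \tilde\Psi_\eta-\tilde a),\qquad\mathcal L^5U=(\tilde a_\zeta,\ \tilde B_\zeta+\langle\tilde P\rangle).
\end{aligned}$$

The outer components use the *flat geometry* $\Phi=x(r)\mathbf e$, where $h,x$ solve (4) with $S=S_0$. For $\psi=ch\Psi^o$ and $p=cP^o/h$ they are
$$\mathcal L^3U=c^{-1}h^2(\nabla p-\Delta u),\qquad\mathcal L^4U=(\psi/(ch),\ \psi_y/c).$$

To bound the outer coefficients, let $\mathcal Ig=(ch)^{-1}\int_0^\zeta hg\,d\zeta$. It solves $(\partial+S)\mathcal Ig=g$. If $S\in\mathcal C^{n+1}_1$ and $|S-S_0|\le|S_0|/20$, then (6) gives

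$$\mathcal I:\mathcal C^{n+1}_\gamma\to\mathcal C^{n+2}_{\gamma-1}\qquad(\gamma\ge0).\tag8$$

We have $x/h=\mathcal I1$ and $m/h=\mathcal IB_e$. With $Z=\Phi/h$, the physical gradient is

$$h\nabla=\mathsf J^{-\top}h_0\nabla_w,\qquad\mathsf J=h_0\nabla_wZ+\frac{c_0}cS\,Z\otimes\mathbf e.\tag9$$

In the flat geometry, $\mathsf J$ is bounded and holomorphic in $c$ with values in $\mathcal C^{n+1}_0$, and it is the identity at $c=c_0$. So $\mathcal L_c$ is bounded and holomorphic on $\mathbb D$.

**Lemma 1.** For $\alpha\in\{0,\frac12\}$ and $c\in\mathbb D$, the operator $\mathcal L_c:\mathcal X^n_\alpha\to\mathcal Y^n_\alpha$ is invertible, with uniformly bounded inverse.

*Proof.* By Cauchy's estimate, after shrinking $\delta$, it suffices to treat $c=c_0$. We use the local Schauder estimates for the Dirichlet problem for $\Delta^2$, including their divergence form [18]. They bound $\psi$ in $C^{k+2,1/2}$, for $k\ge0$, by the force in $C^{k-1,1/2}$, the boundary data in $C^{k+2,1/2}\times C^{k+1,1/2}$, and a weak norm of $\psi$.

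*The outer problem.* This is the Stokes problem in the $w$ half-plane, and it is decoupled from the rest. Put $\mathsf W=W\vartheta^{1/2}$. After dividing by $c$, the required sizes are $\psi=O(\rho\mathsf W)$ and $p=O(\mathsf W/\rho)$. The weight $\mathsf W$ is nondecreasing, and $\mathsf W(\rho')/\mathsf W(\rho)\lesssim(\rho'/\rho)^{3/4}$ for $\rho'\ge\rho$.

Split the data into dyadic pieces supported where $\rho\simeq\rho_j$. Lift the boundary data of each piece, and solve using Boggio's half-plane Green function for $\Delta^2$, which is bounded at infinity. With the Schauder estimates this gives

$$|\psi_j|\lesssim\rho_j\mathsf W(\rho_j)\min(1,\rho^2/\rho_j^2),\qquad|p_j|\lesssim\rho_j^{-1}\mathsf W(\rho_j)\min(1,\rho_j^2/\rho^2),$$

and the same bounds for the rescaled Hölder norms. The sums over $j$ have the required sizes. A homogeneous solution with $\psi=o(|w|^2)$ vanishes, by the Schauder estimate on large half-discs.

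*The strip.* Let $(g_1,g_2)$ be the fifth component of the data. Then $\tilde a=\int_0^\zeta g_1$. This determines the Dirichlet data of $\tilde\Psi$, on both walls by symmetry.

Solve the flat Stokes problem in the strip with these data and the given force. For data supported in $|z-z_0|\le1$, apply Lax–Milgram in $H^2_0$ with the weight $e^{\kappa|z-z_0|}$, where $\kappa>0$ is a small absolute constant. This gives an exponentially decaying solution. It also gives uniqueness among solutions growing more slowly than $e^{\kappa|z|/2}$.

Our weights vary at rate $O(\epsilon+n\sqrt{c_0})\ll\kappa$, and $\partial_z$ commutes with the problem. Summing the pieces yields $\tilde\Psi\in\mathcal S^{n+2}_{3/2}$ and an even pressure $P_1$ with $\nabla P_1\in\mathcal S^{n-1}_{3/2}$. Normalize $Q=\langle P_1\rangle$ by $Q(0)=0$.

*The mean pressure.* Necessarily $\tilde P=P_1-Q+\Pi(\zeta)$, where $\Pi$ is even. With $g=(g_2)_e$, the remaining equations are

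$$\Pi_z-S_0\Pi+\tfrac12S_{0,\zeta}\tilde S=Q_z,\qquad\tilde S_\zeta=2(g-\Pi),\qquad\tilde S(0)=0.\tag{10}$$

Substituting the second equation into the term $S_0\Pi$ gives
$$(c\Pi+\tfrac12S_0\tilde S)_\zeta=cQ_\zeta+S_0g.$$
So, for some constant $K$,

$$-\tilde S_z+S_0\tilde S=2(G+K),\qquad G=cQ-cg+\int_0^\zeta S_0g\,d\zeta=O(W\vartheta^{5/2}).$$

The only solution with admissible growth is $\tilde S=2h_0\int_z^\infty(G+K)h_0^{-1}dz$. The condition $\tilde S(0)=0$ determines $K$ and gives $|K|\lesssim W(0)c^{5/4}$. By (6), $|\tilde S|\lesssim W\vartheta^{3/2}$.

Since $\Pi/h_0\to0$ at infinity, the first equation in (10) gives
$$\Pi=-h_0\int_z^\infty h_0^{-1}\big(Q_z-\tfrac12S_{0,\zeta}\tilde S\big)\,dz=O(W\vartheta^{1/2}).$$
The derivative bounds follow by differentiating (10). Finally, $\tilde B=\int_0^\zeta(g_2-\Pi)$. Every step was forced, so the solution is unique. ∎

## 4. Exact steady necks

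Put $\mathcal E_c(U)=\mathcal F_c(U)-\mathcal L_cU$.

**Lemma 2.** Let $r_1\le4\epsilon$. Suppose that $\|U\|_{n,0}\le K$ and that $\vartheta(r_1)^{1/2}\|U\|_{1,0}$ is below a small absolute constant. Then, on $r\le r_1$, the map $\mathcal E_c(U)$ is holomorphic in $(c,U)$, and

$$\|\vartheta^{-1/2}\mathcal E_c(U)\|_{n,0}\le C_K,\qquad\|\vartheta^{-1/2}D\mathcal E_c(U)V\|_{n,\alpha}\le C_K\|V\|_{n,\alpha}\quad(\alpha=0,\tfrac12).$$

*Proof.* In this region $\hat\zeta=\zeta$.

*Film.* Let $\Psi_0$ be the explicit part of $\Psi$ in (5). It satisfies the boundary conditions with $a=1+2\zeta$, so $\mathcal F^2=\mathcal L^2U$. The function $D_1\Psi_0$ is a polynomial in $\eta$ with coefficients in $\mathcal C_1^{n+1}$. Hence $D_0D_1\Psi_0\in\mathcal S^n_2$, and

$$\Omega=2+24\zeta\eta+\Delta_c\tilde\Psi\pmod{\mathcal S^n_2}.$$

Using (7), we obtain modulo $\mathcal S^{n-1}_2$

$$\begin{aligned}
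D_{-1}P-\Omega_\eta&=(2b^2-24)\zeta+\partial\tilde P-S_0\langle\tilde P\rangle+b\tilde S-\Delta_c\tilde\Psi_\eta,\\
P_\eta+D_{-1}\Omega&=2S+\tilde P_\eta+\partial\Delta_c\tilde\Psi-2S .
\end{aligned}$$

Since $b^2=12$, this is $\mathcal L^1U$.

*Outer region.* Let $R_0$ be the flat value of $x/h$. By (8),
$$x/h-R_0=-\mathcal I(\tilde SR_0)\in\mathcal C^{n+2}_{-1/2},\qquad m/h\in\mathcal C^{n+2}_{1/2}.$$
So $Z$ differs from its flat value by an element of $\mathcal C^{n+2}_{-1/2}$, and $\mathsf J$ differs by an element of $\mathcal C^{n+1}_{1/2}$. In particular $\mathsf J$ is invertible.

The stream function $cy$ solves the Stokes equations exactly. Therefore (9) gives $\mathcal F^3-\mathcal L^3U\in\mathcal C^{n-1}_3$. Also
$$\mathcal F^4-\mathcal L^4U=(m/h+\tfrac12,\ 1-a)+(0,\mathcal C^{n+1}_1)\subset\mathcal C_0^{n+2}\times\mathcal C_1^{n+1}.$$

*Strand.* By rule 3, modulo $\mathcal C^n_1$ we have
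$$\Omega=2,\quad P=-b+\langle\tilde P\rangle,\quad a=1,\quad B=\Omega^o=P^o=0.$$
Hence $\mathcal F^5-\mathcal L^5U\in\mathcal C^n_1$.

Every component has gained a factor $\vartheta^{1/2}$, which is the first bound. All operations used are holomorphic, so Cauchy's estimate gives the second bound for $\alpha=0$.

For $\alpha=\frac12$, fix a cell at radius $r_0$. Multiply $\tilde a_\zeta$, $\tilde B_\zeta$ and the four fluid components of $V$ by a radial cutoff that vanishes a few cells further out. The result has $\|\cdot\|_{n,0}$ norm $\lesssim h_0(r_0)^{1/2}\|V\|_{n,1/2}$. By causality, $D\mathcal E_c(U)V$ is unchanged on the chosen cell. ∎

The coefficient bounds in this proof use the strand only through $(\tilde a,\tilde B)\in\mathcal C^{n+1}_{3/2}$. We need this fact in Section 6.

Let $\chi$ be a fixed cutoff in $r/\epsilon$, equal to $1$ for $r\le2\epsilon$ and to $0$ for $r\ge3\epsilon$.

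**Proposition 3.** For a sufficiently small fixed $\epsilon$ and all small $c>0$, there is a real solution $U_c$ of

$$\mathcal L_cU+\chi\mathcal E_c(U)=0\tag{11}$$

with $\|U_c\|_{1,0}\le C\epsilon^{1/2}$. It is a steady neck on $r\le2\epsilon$.

Let $\mathcal A_c=\mathcal L_c+\chi D\mathcal E_c(U_c)$. For every $n$, every $c_0$ small depending on $n$, and $\alpha\in\{0,\frac12\}$, both $U_c\in\mathcal X_0^n$ and $\mathcal A_c^{-1}:\mathcal Y^n_\alpha\to\mathcal X^n_\alpha$ extend holomorphically to $\mathbb D$, with bounds independent of $c_0$.

*Proof. Step 1: the level $n=1$.* By Lemmas 1 and 2, the map $-\mathcal L_c^{-1}\chi\mathcal E_c$ and its derivative are $O(\epsilon^{1/2})$ on the unit ball. Fix $\epsilon$ so small that it is a contraction. Its fixed point is holomorphic in $c$, and $\mathcal A_c$ is inverted by a Neumann series.

Equation (11) does not involve $c_0$. For comparable values of $c_0$, the norms with $\alpha=0$ are uniformly equivalent. By uniqueness, $U_c$ does not depend on $c_0$.

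It remains to reach higher $n$ without decreasing $\epsilon$.

*Step 2: away from the centre.* We use Angenent's parameter trick [19]. Let $\Theta_\sigma$ be the dilation $w\mapsto e^\sigma w$. It acts on the line as the boundary of the half-plane, and on the strip through the first variable. For $|\sigma|\le1$ it acts boundedly on all our spaces.

The function $U_c\circ\Theta_\sigma$ solves (11) with two changes. The explicit coefficients are composed with $\Theta_\sigma$, and the derivatives are multiplied by a factor lying in every $\mathcal C_0^k$. The $\sigma$-derivatives of these coefficients lie in the same classes as the coefficients themselves. So the transformed equation is smooth in $(\sigma,U)$, with uniform bounds.

By the implicit function theorem and uniqueness, $(w\cdot\nabla_w)^jU_c$ is bounded in $\mathcal X^1_0$ for every $j$. For $r\gtrsim\sqrt{c_0}$, the field $w\cdot\nabla_w$ is a nondegenerate multiple of $\vartheta^{-1}\partial_z$. This bounds all radial derivatives there.

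The momentum equations can be solved for the third transversal derivative of the stream function and the first transversal derivative of the pressure. Differentiating them bounds the remaining derivatives inductively. So $U_c$ is bounded at level $n$ on $r\gtrsim\sqrt{c_0}$.

*Step 3: the centre.* Write $\chi=\chi_1+\chi_2$, with $\chi_1$ supported in $r\le3\sqrt{c_0}$ and $\chi_2$ in $r\ge2\sqrt{c_0}$. By Step 2, $g=\mathcal L_c^{-1}\chi_2\mathcal E_c(U_c)$ is bounded in $\mathcal X_0^n$.

By Lemma 2, $\chi_1\mathcal E_c$ and its derivative are $O(c_0^{1/4})$ on any fixed ball. So for small $c_0$, the map $U\mapsto-g-\mathcal L_c^{-1}\chi_1\mathcal E_c(U)$ is a contraction of a large ball, at level $n$ and at level $1$. Its fixed point is $U_c$, which is therefore bounded in $\mathcal X^n_0$.

Steps 2 and 3 apply equally to $\mathcal A_cV=f$ with $f\in\mathcal Y^n_\alpha$, using difference quotients in $\sigma$ of order at most $n-1$. Holomorphy at level $n$ follows from these bounds and holomorphy at level $1$. ∎

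From now on $\epsilon$ is fixed, and constants may depend on it.

## 5. The limiting cone

**Lemma 4.** There are constants $a_\pm=1\pm2\epsilon+O(\epsilon^{3/2})$ and $B_\pm=\pm b\epsilon+O(\epsilon^{3/2})$ such that the steady necks satisfy
$$(a,B)(\pm\epsilon)=(a_\pm,B_\pm)+O(c^\delta)\qquad\text{as }c\to0.$$

*Proof. Step 1: wedge flows.* Consider a sector $|\varphi|\le\beta/2$ whose walls move radially with velocities $v_1\pm v_2$. Taylor's scraping flow in this sector is

$$\psi_{\rm w}=|\mathbf x|\Big[C_1\big(\varphi\cos\varphi-\tfrac\beta2\cot\tfrac\beta2\sin\varphi\big)+C_2\big(\varphi\sin\varphi-\tfrac\beta2\tan\tfrac\beta2\cos\varphi\big)\Big],$$

$$C_1=-\frac{2v_1\sin(\beta/2)}{\beta-\sin\beta},\qquad C_2=\frac{2v_2\cos(\beta/2)}{\beta+\sin\beta},\qquad p_{\rm w}+i\omega_{\rm w}=\frac{2(C_1+iC_2)}{|\mathbf x|e^{i\varphi}}.\tag{12}$$

*Step 2: comparison with a wedge.* Fix $r\in[c^\kappa,\epsilon]$, with $\kappa$ small, and dilate space so that $x(r)=1$. In this step, $\lesssim$ and $O(\cdot)$ hide fixed powers of $1/r$.

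On $c^2\le|x|\le c^{-2}$ we have $||\zeta|-r|\lesssim c|\log c|$. Hence, on $c\le\pm x\le1/c$,
$$a=a(\pm r)+O(c^{1/2}),\qquad Y/x=B(\pm r)+O(c^{1/2}),$$
and the errors obey the same bounds after two applications of $x\partial_x$.

Work either in the right half of the film or in the outer region. Let $\psi_{\rm w}$ be the wedge flow with the frozen data $(a,B)(\pm r)$ and unit sliding rate. Then $v=\psi/c-\psi_{\rm w}$ is biharmonic, and it is $O(|\mathbf x|)$ in the scale-invariant $C^{3,1/2}$ norm. Its Dirichlet data have a lift $v_0$ with $|\nabla^2v_0|\lesssim c^{1/2}/|\mathbf x|$.

Let $I_j$ be the integral of $|\nabla^2(v-v_0)|^2$ over $2^{-j}<|\mathbf x|<2^j$. Test the equation with a radial cutoff times $v-v_0$, and use Poincaré's inequality on circular arcs. This gives the Saint-Venant inequality
$$I_j\le C_0(I_{j+1}-I_j)+O(c|\log c|)\qquad(2^{j+1}\le1/c),$$
with an absolute constant $C_0$. Since $I_j\lesssim|\log c|$ throughout this range, iteration yields $I_j\lesssim c^\delta$ for $2^j\le c^{-1/2}$.

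By interpolation, with a smaller $\delta$,
$$|\nabla^kv|\lesssim c^\delta|\mathbf x|^{1-k}\qquad(k=2,3,\ \ \tfrac12\le|\mathbf x|\le c^{-1/3}).$$
At $|\mathbf x|=c^{-1/3}$, both $p/c$ and $p_{\rm w}$ are $O(c^{1/3})$. Integrating the pressure gradient inward gives $p/c-p_{\rm w}=O(c^\delta)$ at $|x|=1$.

Now choose $\kappa$ so small that the hidden powers of $1/r$ are at most $c^{-\delta/2}$. Then $\Omega,P,\Omega^o,P^o$ at $\zeta=\pm r$ agree with their wedge values up to $Cc^{\delta/2}$.

*Step 3: a stable ODE.* Put $\mathbf v(r)=(a_e,a_o,B_e,S)(r)$. By Proposition 3, $\mathbf v(r)$ lies in the ball $\mathcal K_r$ of radius $r$ about $(1,2r,0,2br)$.

The film wedge has opening $\beta=\arctan B(r)-\arctan B(-r)$, and the outer wedge has opening $\pi-\beta$. The wall speeds are $(a\sqrt{1+B^2})(\pm r)$, one outward and one inward.

By (12), the wedge values of $\Omega,\Omega^o,P^o$ are smooth functions of $\mathbf v$ near $(1,0,0,0)$. The wedge values of $P$ have the form $-12(a_o/S)G_1+G_2$, with $G_i$ smooth and $G_1(1,0,0,0)=1$.

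On $\mathcal K_r$, the ratio $a_o/S$ is bounded and its gradient is $O(1/r)$. Its product with a smooth function vanishing at $(1,0,0,0)$ is therefore uniformly Lipschitz. So $\mathcal F^5=0$ becomes

$$\frac{d\mathbf v}{dr}=\Big(0,0,0,\frac{24a_o}S\Big)+\mathcal V(\mathbf v)+O(c^{\delta/2})\qquad(c^\kappa\le r\le\epsilon),$$

where $\mathcal V$ does not depend on $c$ and is uniformly Lipschitz on the balls $\mathcal K_r$.

Let $\mathbf d$ be the difference of the solutions for $c$ and for $c'\in[c/2,c]$. The difference of the singular terms is $(24/S)(d_2-\theta d_4)$. Here $\theta$ is the value of $a_o/S$ for one of the solutions, so $\theta\ge\frac18$. Hence
$$N=\max(|d_1|,|d_2|,|d_3|,|d_4|/8)$$
satisfies $N'\le CN+Cc^{\delta/2}$ and $N(c^\kappa)\le2c^\kappa$. Thus $N(\epsilon)$ is bounded by a power of $c$. Summing over dyadic values of $c$ proves the convergence. The values of $a_\pm,B_\pm$ follow from (5) and (7). ∎

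We shall use the two-constants theorem in the following form. If a holomorphic function is $O(1)$ on $\mathbb D$ and $O(c_0^\delta)$ on its real diameter, then it is $O(c_0^{\delta'})$ on the disc of half the radius. With Lemma 4 and Cauchy's estimate, this gives

$$c\,\partial_c(a,B)(\pm\epsilon)=O(c^\delta).\tag{13}$$

## 6. Closing the neck in finite time

Set
$$c(t)=e^{-1/(T-t)},\qquad\Gamma=-\dot c/c=(\log c)^2,\qquad\mathsf d=c\,\partial_c .$$
Let $d$ be the value of $h(0)$ for which the steady neck has $h(\epsilon)=1$. Then

$$\log(1/d)=c^{-1}\int_0^\epsilon S\,d\zeta\simeq\epsilon^2/c.\tag{14}$$

We seek a solution $U=U_c+V(c)/c$ with $h(0)=d$. Errors are measured on $r\le\epsilon$. There we put $\ell=-\log h_0=b(\epsilon^2-r^2)/c_0$, and we have

$$\vartheta^{-1}\le C_\kappa h_0^{-\kappa}\qquad\text{for every }\kappa>0.\tag{15}$$

Let $\mathcal G(V)$ be the error in the full time-dependent problem. Its components are:

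- $h^2$ times the left side of the momentum equation in (1), in each region;
- $h^{-1}$ times the error in the first condition of (2), on each side;
- the error in the second condition of (2), on each side;
- $h$ times the errors in (3).

Without time derivatives and inertia, $\mathcal G(V)$ equals $c\mathcal F_c(U_c+V/c)$.

**Lemma 5.** We have $\mathcal G(V)=\mathcal A_cV+\mathcal N(V)$, where
$$\mathcal N(V)=\mathcal N_0(c,V)+\Gamma\mathcal N_1(c,V)+\Gamma\mathcal N_2(c,V)\,\mathsf dV .$$
The maps $\mathcal N_i$ are holomorphic and uniformly bounded for $c\in\mathbb D$ and $\|V\|_{n,1/2}<\delta$. The first two take values in $\mathcal Y^n_{3/4}$, and the third in linear maps $\mathcal X^n_{1/2}\to\mathcal Y^n_{3/4}$. Moreover, $\mathcal N_0(c,0)$ and $\mathcal N_1(c,0)$ are $O(c_0^\delta)$.

*Proof.* By the second bound in (6), the strand components of $V/c$ have norm $\lesssim\|V\|_{n,1/2}$ in $\mathcal C^{n+1}_{-1/2}$ with weight $h_0^{1/2}$. The integration in $\zeta$ cancels the factor $1/c$. These components change $\log h$ by $O(\|V\|_{n,1/2})$. Therefore $h_0^{1.1}\lesssim|h|\lesssim h_0^{0.9}$.

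*The steady terms.* The expression $c\mathcal F_c$ is linear in $c,c\Psi,cP,c\Psi^o,cP^o,ca_\zeta,cB_\zeta$. Its coefficients are determined by $(\tilde a,\tilde B)\in\mathcal C^{n+1}_{3/2}$.

Fix a cell at radius $r_0$ and replace $V$ by $\mu V$, with complex $|\mu|\le2h_0(r_0)^{-0.4}$. By (15), the strand perturbation remains small in the unweighted space $\mathcal C^{n+1}_{3/2}$ up to that cell. By causality, $c\mathcal F_c(U_c+\mu V/c)$ is $O(\vartheta^{-C})$ on the cell, and it is holomorphic in $\mu$. Cauchy's estimate then gives
$$c\mathcal F_c(U_c+V/c)-\mathcal A_cV=O(h_0^{0.8}\vartheta^{-C}),$$
which lies in $\mathcal Y^n_{3/4}$ by (15).

*The time-dependent terms.* Let a dot denote $\partial_t$ in the reference coordinates, and let $\Sigma=\int_0^xdx/a=h\,\mathcal I(1/a)$. Up to sign, the additional terms are

$$\mathcal I(\dot Y-B\dot x),\qquad\dot x-a\dot\Sigma,\qquad\varrho\big(h^2\dot u+h(u-\dot\Phi)\cdot(h\nabla)u\big).\tag{16}$$

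The quantities $x,Y,\Sigma,\Phi$ are holomorphic in $(c,V)$. They have size $h_0^{0.9}\vartheta^{-C}$, with $n+2$ derivatives. The velocity $u$ is holomorphic and $O(\vartheta^{-C})$, with $n+1$ derivatives.

For each such quantity $Q$ we have $\dot Q=-\Gamma(c\,\partial_cQ+D_VQ\,\mathsf dV)$. Cauchy's estimate and (15) give the stated form and bounds. No spatial derivative is lost in (16).

*Smallness at $V=0$.* Here $u=O(c)$, which handles the inertial terms. Take $c=c_0$. Since $\epsilon-r\lesssim c\ell$ and $\mathsf d(a_\zeta,B_\zeta)=O(1)$, estimate (13) gives
$$\mathsf d(a,B)=O(c^\delta(1+\ell)).$$
The same bound holds with $x$ fixed in place of $\zeta$, because $\partial_z(a,B)=O(c)$ and $\mathsf dx/h=O((1+\ell)/\vartheta)$. Also
$$\mathsf dY(0)=O(d/c)=O(c\,h_0(0)^{0.85}).$$

Integrating in $x$, we find that the first two terms of (16) are $O(\Gamma c^\delta h_0^{0.8})$ pointwise. Interpolation with the bound at level $n+1$ gives a power of $c$ at level $n$. The two-constants theorem extends this to complex $c$, after shrinking $\mathbb D$. ∎

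**Proposition 6.** There is a real $V(c)$ such that, for all $n,j,N$ and all $c$ small depending on $n$,
$$\|\mathsf d^jV\|_{n,1/2}\le Cc^\delta,\qquad\|\mathsf d^j\mathcal G(V)\|_{n,N}\le Cc^\delta .$$
The second norm is taken on $r\le\epsilon$. The constant $C$ depends on $n,j,N$, and $\delta$ depends on $n$.

*Proof.* We cancel the error on smaller and smaller neighbourhoods of the neck, and keep the part outside them.

Let $\Xi$ be a function of Gevrey class 2, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. With $\ell=b(\epsilon^2-r^2)/c$, put $\Xi_i=\Xi(\log(\ell/i^2))$, extended by zero where $\ell\le0$. Thus $\Xi_i=0$ for $\ell\le i^2$, and $\Xi_i=1$ for $\ell\ge3i^2$.

Starting from $V^0=0$ and $f_1=\mathcal N(0)$, define

$$V^i=V^{i-1}-\mathcal A_c^{-1}(\Xi_if_i),\qquad f_{i+1}=\mathcal N(V^i)-\mathcal N(V^{i-1}).$$

The data $\Xi_if_i$ have bounded support. By uniqueness, the sequence depends neither on $n$ nor on the weight.

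Fix $c=c_0$ and define
$$|\!|\!|v|\!|\!|_\lambda=\sum_{j\ge0}\frac{\lambda^j}{(j!)^2}\|\mathsf d^jv\| ,$$
using $\|\cdot\|_{n,1/2}$ for unknowns and $\|\cdot\|_{n,3/4}$ for errors. For $\lambda\le\lambda_0$ small, these norms have three properties.

- They are submultiplicative, by Leibniz's rule. Expanding in power series, $\mathcal A_c^{-1}$ is bounded and the $\mathcal N_i$ are Lipschitz on a small ball.
- We have $|\!|\!|\mathsf dv|\!|\!|_{\lambda/2}\le C\lambda^{-1}|\!|\!|v|\!|\!|_\lambda$.
- The $\Xi_i$ are uniformly bounded multipliers, because $\mathsf d\log\ell=-1$.

Let $\lambda_i=2^{-i}\lambda_0$ and $E_i=|\!|\!|f_i|\!|\!|_{\lambda_i}$. On the support of $\Xi_i$ we have $h_0^{1/4}\le e^{-i^2/4}$. Therefore, as long as the iterates remain in the small ball,

$$|\!|\!|V^i-V^{i-1}|\!|\!|_{\lambda_i}\le Ce^{-i^2/4}E_i,\qquad E_{i+1}\le C\,\Gamma\,2^ie^{-i^2/4}E_i,\qquad E_1\le C\Gamma c^\delta .$$

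Since $c^{\delta/2}\Gamma^i\le(Ci)^{2i}$, it follows that
$$E_i\le Cc^{\delta/2}e^{-i^3/20}.$$
For small $c$ this keeps all iterates in the ball.

For each $c$ the iteration terminates, because $\Xi_i\equiv0$ once $i^2\ge b\epsilon^2/c$. Its final value $V$ satisfies
$$\mathcal G(V)=-\sum_i\Xi_if_i+\sum_if_i=\sum_i(1-\Xi_i)f_i .$$
On the support of $1-\Xi_i$ we have $h_0^{-N}\le e^{3Ni^2}$. Since $\sum_ie^{3Ni^2-i^3/20}<\infty$, the proposition follows. ∎

### Return to physical variables

Since $x(\epsilon)\simeq1/\epsilon$, our coordinates and their reflections cover the disc $|\mathbf x|<3$. Each physical space or time derivative costs at most a fixed power of $(h_0(T-t))^{-1}$.

Call a function *negligible* if all its physical derivatives are $O\big((h_0(T-t))^N\big)$ for every $N$. Proposition 6 gives these bounds for all the errors.

So far, level-$n$ regularity is known only for $t>T_n$, where we may assume $T_n\uparrow T$. Take a partition of unity subordinate to the intervals $(T_{n+1},T_{n+3})$. On the $n$th interval, mollify $U$ in the reference variables, preserving its symmetry. The neck has positive width on this interval. So the change in the fields and errors can be made as small as we like in $C^{n-2}$.

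We obtain $(Y,a,\psi,p)$ on $\{|\mathbf x|<3\}\times[T_0,T)$, smooth up to the strands, with these properties.

**(i)** The errors in (2), in (3), and in the momentum equation on each side are negligible.

**(ii)** The velocity is bounded, and $|a-1|+|B|\le C\epsilon$.

**(iii)** Away from the origin, the functions $Y-B_\pm x$ and $a-a_\pm$ (for $\pm x>0$), and $\psi,p$, vanish to infinite order at $t=T$.

**(iv)** We have $h(0)=d$, $Y_{xx}(0)=(b+o(1))c/d$, and $\omega(0)=(2+o(1))c/d$.

For (iii), note that $\ell$ is bounded away from the origin. There the listed functions are $O(c^\delta)$, by Lemma 4 and Proposition 6. Their derivatives are bounded by powers of $(T-t)^{-1}$, so interpolation gives the claim. Property (iv) follows from (5), since $V/c$ is $O(h_0(0)^{1/2}c^{-C})$ at the centre.

## 7. Proof of the theorem

### Converting the errors into a smooth force

Let the curve be given locally by $\nu=0$, with $\nabla\nu\ne0$. Let $F^\pm$ be the left side of the momentum equation on its two sides. We modify $\psi$ and $p$ by power series in $\nu$, whose coefficients are functions on the curve.

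1. On each side, add $\alpha_0+\alpha_1\nu$ to $\psi$ so that its prescribed Dirichlet data hold exactly.
2. On one side, add $\alpha_2\nu^2$ to $\psi$ and $\beta_0$ to $p$. This changes $[\omega]$ and $[p]$ arbitrarily, so the force balance can be made exact.
3. For $j=0,1,2,\dots$, add $\alpha_{j+3}\nu^{j+3}$ to $\psi$ and $\beta_{j+1}\nu^{j+1}$ to $p$ on that side.

The $j$th addition in step 3 changes $F$ by
$$(j+1)\nu^j\Big(\beta_{j+1}\nabla\nu-(j+2)(j+3)\,\alpha_{j+3}|\nabla\nu|^2(\nu_y,-\nu_x)\Big)+O(\nu^{j+1}).$$
The inertial terms are contained in the remainder. The two vectors form a basis, so we can cancel the jump of $\partial_\nu^jF$ without disturbing the earlier steps.

Each coefficient is a differential polynomial, without constant term, in the boundary errors and the jumps of the derivatives of $F$. In particular, the coefficients vanish on any open set where those errors and jumps vanish.

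Apply this first to the upper strand, with $\nu=y-Y$, and extend by symmetry. By (i), all coefficients are negligible. Sum the series as in Borel's lemma, cutting off the $j$th term at $|\nu|\le\varepsilon_jh$. If $\varepsilon_j\le\frac14$ decreases fast enough, the sum is negligible and does not reach the other strand.

We now have an exact solution of (1) in $\{|\mathbf x|<2\}\times[T_0,T)$. Its force is smooth across the strands, and all derivatives of the force tend to zero uniformly as $t\to T$. Properties (ii)–(iv) still hold.

### Closing the curve

Take $s_0(t)=\int_t^Tc$, and let $X_{\rm loc}(s,t)$ be the resulting parametrization of the upper strand. Put $\mathbf t_\pm=a_\pm(1,B_\pm)$. By Lemma 4, these vectors are not parallel and have different lengths.

Choose a closed curve $X_*$ such that:

- $X_*(s+\pi)=-X_*(s)$, and $X_*(s)=s\,\mathbf t_\pm$ for $0\le\pm s\le1$;
- it is smoothly embedded apart from the contact $X_*(0)=X_*(\pi)=0$;
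- it stays outside the disc of radius $\frac34$ for $1\le s\le\pi-1$;
- each of its two lobes has area $\pi/2$.

For $|s|\le\pi/2$ define
$$X=X_*+\chi_*(s)(X_{\rm loc}-X_*)+\mu(t)\,\mathbf n(s),$$
and extend by $X(s+\pi)=-X(s)$. Here $\chi_*=1$ on $|s|\le0.8$ and is supported in $|s|<1$. The field $\mathbf n$ is a nonzero outward normal bump supported in $1<s<\frac32$.

By the implicit function theorem, for $t$ near $T$ we can choose $\mu(t)\to0$ so that the enclosed area is $\pi$. The function $\mu$ is smooth up to $T$. Indeed, by (2), the time derivative of the film area over $|x|\le\frac12$ is determined by the values of $\psi$ at $x=\pm\frac12$, and these are smooth by (iii).

For $t\in[T_1,T)$, with $T_1$ close to $T$, the curve $X$ is embedded and meets $\{|\mathbf x|<\frac12\}$ exactly in the two strands.

Any two smooth embeddings of the circle in the plane with the same orientation are smoothly isotopic. So we can extend $X$ smoothly to $0\le t\le T_1$, with $X=(\cos s,-\sin s)$ near $t=0$. Applying a time-dependent dilation, we keep the enclosed area equal to $\pi$.

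### Extending the fluid

Define the boundary value of the stream function by
$$\partial_s\psi_b=X_t\wedge X_s,\qquad\psi_b(s_0(t),t)=0.$$
It is single-valued because the area is constant. For $t\ge T_1$ it is $\pi$-periodic, so it agrees with the local stream function on both strands.

Multiply the local fields $\psi,p$ by a cutoff supported in $\{|\mathbf x|<\frac12,\ t>T_1\}$ and equal to $1$ near $(0,T)$. Add to $p$ the indicator function of the interior of the curve, times a cutoff in time that equals $1$ near $t=0$ and vanishes for $t\ge T_1$.

These fields solve (1) with $F=0$ near $t=0$, and with a smooth force near $(0,T)$. The remaining boundary errors and jumps are supported where the curve is uniformly embedded. By (iii), they are smooth up to $t=T$. Apply the correction procedure once more, with $\nu$ the signed distance to the curve. It changes nothing near $t=0$ or near $(0,T)$.

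The result is a classical solution on $[0,T)$. Its force is smooth on $\mathbb R^2\times[0,T]$, has compact support, and vanishes near $t=0$. Extend the force past $T$ to an element of $C_c^\infty$. Finally, reflect in the $x$-axis to obtain the stated initial orientation.

Statements (a) and (b) follow from (ii) and (iii). Statement (c) follows from (iv) and (14). Statement (d) holds because the local force is negligible. ∎
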